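# BOCKSTEINS, REGULARITY AND COMPUTATION IN INTEGRAL GROUP COHOMOLOGY

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We study the degrees in which the integral cohomology ring of a finite group $G$ is generated. Over a field, Symonds' proof of Benson's regularity conjecture gives the bound $|G|-1$. We show that over the integers the growth is exponential. There are $2$-groups of arbitrarily large order $N$ which need a generator of degree at least $2^{N^c}$, for a constant $c>0$, and every group of order $N$ has generators and relations in degrees at most $2^{N^{1+o(1)}}$. The same two-sided estimate holds for the Castelnuovo–Mumford regularity, and for the degree at which the additive structure becomes quasi-polynomial.

The lower bound holds at every prime, and over every local coefficient ring not containing a field. The construction also shows that arbitrary homogeneous prime ideals give rise to associated primes of integral cohomology rings.

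## 1. Introduction

This paper is about how far one has to compute in order to know the integral cohomology of a finite group $G$. The ring $H^*(G,\mathbb Z)$ is finitely generated by the theorem of Evens and Venkov (see [8]), but that theorem gives no bound on the degrees involved.

For coefficients in a field, Benson [2] related the problem to Castelnuovo–Mumford regularity, and conjectured that $\mathsf{Reg}\,H^*(G,\mathbb F_p)=0$. Symonds [13] proved the conjecture, and deduced that for $G\ne1$ the ring $H^*(G,\mathbb F_p)$ is generated in degrees at most $|G|-1$. His theorem also implies that the number of cyclic summands of $H^k(G,\mathbb Z)_{(p)}$ is a quasi-polynomial function of $k$ for all $k\ge1$. It is natural to ask whether the rest of the integral structure is as well behaved.

**Question 1.1.** Is $\mathsf{Reg}\,H^*(G,\mathbb Z)$ bounded? Is $H^*(G,\mathbb Z)$ at least generated in degrees bounded by a polynomial in $|G|$?

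Our first theorem answers both parts in the negative. It is proved in §§5 and 6.

**Theorem 1.2.** *Let $p$ be a prime. For all sufficiently large $n$ there is a $p$-group $G$ of nilpotency class two, with $|G|\le p^{1500n}$ and a faithful permutation representation of degree at most $500p^{13}n$, which has the following properties.*

(i) *$H^*(G,\mathbb F_p)$ is the tensor product of an exterior algebra on classes of degree one and a polynomial algebra on classes of degree two.*

(ii) *Let $R$ be $\mathbb Z$, or any commutative local ring of residue characteristic $p$ in which $p\neq0$. Then the $R$-algebra $H^*(G,R)$ is not generated in degrees at most $2^{2^n}$.*

(iii) *$\mathsf{Reg}\,H^*(G,\mathbb Z)>2^{2^n}$.*

(iv) *There are $t\in H^2(G,\mathbb Z)$ and $\xi\in H^3(G,\mathbb Z)$ such that $\xi$ is annihilated by some power of $t$, but not by $t^{2^{2^n}}$.*

(v) *The number of cyclic summands of order $p$ in $H^k(G,\mathbb Z)$ differs from its eventual quasi-polynomial for some $k>2^{2^n}$.*

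By (i), none of this is visible in the mod $p$ cohomology ring, which is that of an abelian group. By (v), the phenomenon is already present in the abelian groups $H^k(G,\mathbb Z)$.

Our second theorem shows that nothing essentially worse can happen. It follows from Theorem 9.1, which gives a finer bound in terms of the $p$-rank.

**Theorem 1.3.** *Let $G$ be a group of order $N>1$, and set $D=2^{8N(\log_2N)^3}$. Then $\mathsf{Reg}\,H^*(G,\mathbb Z)\le D$, and $H^*(G,\mathbb Z)$ has generators and relations in degrees at most $D$. The number of cyclic summands of any given prime power order in $H^k(G,\mathbb Z)$ is a quasi-polynomial in $k$ for $k>D$.*

We know of no earlier result of either kind for $H^*(G,\mathbb Z)$. Together they give the following corollaries, proved in §9.

**Corollary 1.4.** *The least degree that suffices to generate $H^*(G,\mathbb Z)$ for all groups of order at most $N$ lies between $2^{N^{1/1600}}$ and $2^{N^{1+o(1)}}$ for large $N$. For permutation groups of degree $d$, it is $2^{2^{\Theta(d)}}$.*

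**Corollary 1.5.** *Let $R$ be a commutative ring. If every localization of $R$ at a prime ideal contains a field, then $H^*(G,R)$ is generated in degrees less than $|G|$ for all finite $G\ne1$. Otherwise there is a constant $c>0$ such that $H^*(G,R)$ needs a generator of degree at least $2^{|G|^c}$ for infinitely many $G$.*

Every associated prime of $H^*(G,\mathbb F_p)$ comes from an elementary abelian subgroup; see §7 of [3]. Its variety is therefore the image of a linear space. In §7 we show that the integral situation is quite different.

**Theorem 1.6.** *Let $\mathfrak q$ be any homogeneous prime ideal of $\mathbb F_p[x_1,\dots,x_a]$. There is a $p$-group $G$ such that $H^*(G,\mathbb F_p)$ modulo nilpotents is a polynomial ring $\tilde A$ on $x_1,\dots,x_a$ and further variables, and the preimage of $\mathfrak q\tilde A$ is an associated prime of $H^*(G,\mathbb Z)$.*

For the lower bounds, we attach to each matrix of linear forms a group whose Bockstein is given by that matrix. The logarithm of its order is only linear in the number of rows, columns and variables. Such descriptions of the Bockstein go back to Browder and Pakianathan [4], who express it as a Lie algebra differential for a class of $p$-groups with $p$ odd; see also [11]. Groups satisfying Theorem 1.2(i) were characterized by Minh and Symonds [10]. Our matrix comes from the monoids of Mayr and Meyer [9], whose use in producing syzygies of large degree is due to Bayer and Stillman [1].

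The upper bound combines Benson's Dickson parameters and Koszul constructions [2] with the squaring argument of Caviglia and Sbarra [5], in the form given by Chardin, Fall and Nagel [6]. Unbounded regularity for a fixed group and varying coefficient modules appears in Totaro's work on twisted Chow groups [15]. Here the action on the coefficients is always trivial.

## 2. Notation and conventions

We write $H[i]^k=H^{k+i}$ for the shift of a graded module, and $\lambda$ for length. Let $R$ be a commutative Noetherian ring, let $\Sigma=R[\zeta_1,\dots,\zeta_r]$ with $|\zeta_i|=n_i>0$, and let $\mathfrak m=(\zeta_1,\dots,\zeta_r)$. For a finitely generated graded $\Sigma$-module $H$, let $a^j(H)$ be the top degree of the local cohomology $H^j_{\mathfrak m}H$, and set
$$\mathsf{Reg}\,H=\max_j\{a^j(H)+j\}.$$
For a cohomology ring we use any finite set of classes of positive even degree over which it is a finite module. The result does not depend on the choice. Since local cohomology commutes with localization, $\mathsf{Reg}\,H^*(G,\mathbb Z)=\max_p\mathsf{Reg}\,H^*(G,\mathbb Z_{(p)})$.

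The *degree* of a rational function is the degree of its numerator minus that of its denominator. Suppose that $\sum_{k\ge0}f(k)T^k$ is rational of degree $e$, with its poles at roots of unity. Then $f(k)$ agrees with a quasi-polynomial for $k>e$, and if $e\ge0$ it differs from it at $k=e$.

The next lemma is standard; compare §5 of [2].

**Lemma 2.1.** (i) *$H$ has generators in degrees at most $\mathsf{Reg}\,H+\sum(n_i-1)$, and relations in degrees at most one more than this.*

(ii) *If all the $n_i$ equal $d$, then $H$ is generated in degrees at most $\max_j\{a^j(H)+jd\}$.*

(iii) *If $R$ is Artinian, then the Hilbert series $\sum\lambda(H^k)T^k$ has degree at most $\mathsf{Reg}\,H$.*

*Proof.* Tensoring the Koszul complex with the stable Koszul complex gives a spectral sequence
$$\operatorname{Tor}^\Sigma_s(H^j_{\mathfrak m}H,R)\Rightarrow\operatorname{Tor}^\Sigma_{s-j}(H,R).$$
The $s$th term of the Koszul complex has generators of degree at most $s+\sum(n_i-1)$, and of degree $sd$ in case (ii). This proves (ii), and shows that $\operatorname{Tor}_s^\Sigma(H,R)$ vanishes above degree $\mathsf{Reg}\,H+s+\sum(n_i-1)$. The cases $s=0,1$ give (i). For (iii), the Hilbert series multiplied by $\prod(1-T^{n_i})$ is the alternating sum of the Hilbert series of these Tor modules. □

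Let $P$ be a Sylow $p$-subgroup of $G$, of order $q=p^m>1$ and $p$-rank $r$. As in §8 of [2], the *Dickson classes* $\zeta_1,\dots,\zeta_r$ are the integral Chern classes of the regular representation of $P$ in degrees $n_i=2(p^m-p^{m-i})$. They are stable, so they come from $G$, and they reduce to a system of parameters for $H^*(P,\mathbb F_p)$. The coefficient exact sequences show that $H^*(P,R)$ is finite over $R[\zeta_1,\dots,\zeta_r]$ for $R=\mathbb Z/p^j$ and for $R=\mathbb Z_{(p)}$. By transfer, $H^*(G,R)$ is a direct summand of this module. Note that $\sum n_i\le2rq\le q^2$.

We write $\tilde\beta\colon H^k(G,\mathbb F_p)\to H^{k+1}(G,\mathbb Z)$ for the integral Bockstein, and $\beta$ for its reduction mod $p$. A mod $p$ class is *integral* if it is the reduction of an integral class, or equivalently if $\tilde\beta$ kills it.

The cochain complex $C^*(G,\mathbb Z_{(p)})$ is a direct sum of shifts of $\mathbb Z_{(p)}$ and of the complexes $\mathbb Z_{(p)}\xrightarrow{p^j}\mathbb Z_{(p)}$. The map $\beta$ is nonzero exactly on the summands with $j=1$. So the rank of $\beta$ into degree $k$ is the number $\nu_k$ of cyclic summands of order $p$ in $H^k(G,\mathbb Z)$.

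**Lemma 2.2.** *Let $R$ be a local ring with residue field $\Bbbk$ of characteristic $p$, and suppose that $p\ne0$ in $R$. Then the image of $H^*(G,R)$ in $H^*(G,\mathbb F_p)\otimes\Bbbk$ lies in $(\operatorname{Ker}\beta)\otimes\Bbbk$.*

*Proof.* Only the summands $R\xrightarrow{p}R$ matter. A cocycle in the first term is killed by $p$. So it is not a unit, and it reduces to zero. □

Let $G=\Gamma\times\mathbb Z/p^2$. Then $H^*(G,\mathbb F_p)=\Lambda(\alpha_0)\otimes H^*(\Gamma,\mathbb F_p)[x_0]$, where $|\alpha_0|=1$, $|x_0|=2$ and $\beta\alpha_0=\beta x_0=0$. The cyclic factor lets us turn information about $\beta$ into information about integral classes.

**Lemma 2.3.** *Let $h\in H^*(\Gamma,\mathbb F_p)[x_0]$ be homogeneous.*

(i) *If $\beta h=0$, then $x_0h+\alpha_0h'$ is integral for some $h'$.*

(ii) *The class $\alpha_0h$ is integral if and only if $h\in\operatorname{Im}\beta$.*

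*Proof.* The integral cochains of $\mathbb Z/p^2$ are homotopy equivalent to $\Lambda(\alpha_0)\otimes\mathbb Z[x_0]$ with $\delta\alpha_0=p^2x_0$. So we may represent cochains on $G$ as $f+\alpha_0g$ with $f,g\in C^*(\Gamma,\mathbb Z)[x_0]$. Such a cochain is a cocycle exactly when $\delta f=-p^2x_0g$.

If $\beta h=0$, then $h$ has a representative $f$ with $\delta f=p^2g$. The cocycle $x_0f-\alpha_0g$ proves (i).

If $h=\beta h'$, then $\alpha_0h=-\beta(\alpha_0h')$ is integral. Conversely, suppose that the class of the cocycle $f+\alpha_0g$ reduces to $\alpha_0h$. Then $g$ represents $h$, and $f=\delta f'+pf''$ for some $f',f''$. So $\delta f''=-px_0g$, and $x_0h\in\operatorname{Im}\beta$. Since $\beta$ acts coefficientwise on polynomials in $x_0$, it follows that $h\in\operatorname{Im}\beta$. □

## 3. The group of a matrix

Let $A=\mathbb F_p[x_1,\dots,x_a]$, and let $M$ be a $b\times c$ matrix of linear forms, regarded as a map $A^c\to A^b$. Write $M_{jk}=\sum_i\phi_{ijk}x_i$ with integers $\phi_{ijk}$. We define $\Gamma(M)$ to be the set $(\mathbb Z/p^2)^a\times(\mathbb Z/p^3)^b\times(\mathbb Z/p^3)^c$ with multiplication
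$$(u,v,w)(u',v',w')=\bigl(u+u',\,v+v',\,w+w'+p^2\phi(u,v')\bigr),$$
where $\phi(u,v')_k=\sum_{i,j}\phi_{ijk}u_iv'_j$. Since $\phi$ is bilinear, this is a group of class at most two. Set
$$G(M)=\Gamma(M)\times\mathbb Z/p^2,\qquad|G(M)|=p^{2a+2+3b+3c}.$$

**Theorem 3.1.** *We have*
$$H^*(G(M),\mathbb F_p)=\Lambda(\alpha_i,\theta_j,\gamma_k)\otimes\mathbb F_p[x_i,y_j,z_k],$$
*where $0\le i\le a$, $1\le j\le b$ and $1\le k\le c$. The exterior generators have degree one, the polynomial generators have degree two, and the $x_i$ are integral. The Bockstein is the derivation*
$$\beta=\sum_{j,k}M_{jk}\,\theta_j\,\frac{\partial}{\partial z_k}.\tag{3.2}$$

*Proof.* It is enough to treat $\Gamma(M)$. Let $\alpha_i,\theta_j,\gamma_k$ be the integer valued $1$-cochains given by the least nonnegative representatives of $u_i,v_j,w_k$. The multiplication rule shows that there are integer valued $2$-cochains $x_i,y_j,z_k$ with
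$$\delta\alpha_i=p^2x_i,\qquad\delta\theta_j=p^3y_j,\qquad\delta\gamma_k+p^2\sum_{i,j}\phi_{ijk}\,\alpha_i\cup\theta_j=p^3z_k.$$
Applying $\delta$ gives $\delta x_i=\delta y_j=0$ and
$$\delta z_k=p\sum_{i,j}\phi_{ijk}\,x_i\cup\theta_j-p^2\sum_{i,j}\phi_{ijk}\,\alpha_i\cup y_j.$$
So all these cochains are cocycles mod $p$. We have $\beta z_k=\sum_jM_{jk}\theta_j$, and $\beta$ kills the others. In particular the classes of degree one square to zero, even when $p=2$.

The classes $\gamma_k,z_k$ restrict to the standard generators of the cohomology of the central subgroup $\{(0,0,w)\}$. The classes $\alpha_i,\theta_j,x_i,y_j$ are the standard generators for the abelian quotient. The Leray–Hirsch theorem now gives the stated ring structure. □

Identify $A^c$ with $\bigoplus Az_k$ and $A^b$ with $\bigoplus A\theta_j$, so that $\beta$ restricts to $M$. The Bockstein lowers the degree in the $z$'s by one and raises the degree in the $\theta$'s by one. It preserves the degrees in $x_0$ and in the $\alpha$'s, $\gamma$'s and $y$'s. Therefore
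$$A^b\cap\operatorname{Im}\beta=\operatorname{Im}M.\tag{3.3}$$
Let $X$ be the free $A\otimes\Lambda(\theta_j)$-module on the monomials in the $z_k$ with all exponents less than $p$. It is a subcomplex, finitely generated over $A$, and
$$H^*(G(M),\mathbb F_p)=X\otimes U,\qquad U=\Lambda(\alpha_i,\gamma_k)\otimes\mathbb F_p[x_0,y_j,z_k^p],\tag{3.4}$$
with $\beta$ acting as zero on $U$. Set $A'=A[x_0,y_j,z_k^p]$.

**Proposition 3.5.** *Let $h\in A^b$ be homogeneous, and let $J\subseteq A$ be the annihilator of its image in $\operatorname{Coker}M$. Set $\xi=\tilde\beta(\alpha_0h)$. If $g\in H^*(G(M),\mathbb Z)$ is homogeneous with reduction $\bar g\in A'$, then $g\xi=0$ if and only if $\bar g\in JA'$.*

*Proof.* We have $g\xi=\pm\tilde\beta(\alpha_0\bar gh)$. By Lemma 2.3(ii), this vanishes if and only if $\bar gh\in\operatorname{Im}\beta$. Expand $\bar g$ as a polynomial in $x_0,y_j,z_k^p$ with coefficients in $A$. By (3.3) and (3.4), the condition says that every coefficient lies in $J$. □

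## 4. The Mayr–Meyer relations

In this section we construct the matrix to which we shall apply §3. We begin with the commutative monoids $\mathcal P_n$ of [9].

The monoid $\mathcal P_0$ has generators $S,F,C_i,B_i$ and relations $SC_i=FC_iB_i^2$, for $1\le i\le4$. To pass from $\mathcal P_n$ to $\mathcal P_{n+1}$, rename the most recent generators $S,F,C_i,B_i$ as $s,f,c_i,b_i$. Then adjoin fourteen new generators $S,F,Q_i,C_i,B_i$ and ten new relations
$$\begin{gathered}
S=Q_1sc_1,\qquad Q_1fc_1b_1=Q_2sc_2,\qquad Q_2fc_2=Q_3fc_3,\\
Q_3sc_3b_1=Q_2sc_2b_4,\qquad Q_3sc_3=Q_4fc_4b_4,\qquad Q_4sc_4=F,\\
Q_2C_ifb_2=Q_2C_iB_ifb_3\qquad(1\le i\le4).
\end{gathered}$$
Thus $\mathcal P_n$ has $14n+10$ generators and $10n+4$ relations, and each side of each relation has length at most five. We include a proof of the property we need.

**Lemma 4.1** (Mayr–Meyer)**.** *Let $e=2^{2^n}$. In $\mathcal P_n$, the word $SC_i$ is equivalent to $FC_iB_i^e$, and no other equivalent word involves $S$ or $F$. This remains true if $B_1,\dots,B_4$ are made invertible.*

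*Proof.* The case $n=0$ is clear. Assume the lemma for $n$, and work in $\mathcal P_{n+1}$ with $C=C_i$ and $B=B_i$. Set
$$w_j=b_1^{e-1-j}b_4^jB^{je}\quad(0\le j<e),\qquad v_k=b_2^{e-k}b_3^kB^k\quad(0\le k\le e).$$
Let $\mathcal W$ consist of the products of $C$ with the words
$$\begin{gathered}
S,\quad Q_1sc_1,\quad Q_1fc_1b_1w_j,\quad Q_2sc_2w_j,\quad Q_2fc_2v_kw_j,\\
Q_3fc_3v_kw_j,\quad Q_3sc_3B^ew_j,\quad Q_4fc_4b_4B^ew_j,\quad Q_4sc_4B^{e^2},\quad FB^{e^2}.
\end{gathered}$$
The new relations preserve $\mathcal W$, whether or not the $B$'s are invertible. Indeed, the fourth relation exchanges $Q_3sc_3B^ew_j$ with $Q_2sc_2w_{j+1}$, the last one exchanges $v_k$ with $v_{k+1}$ in the presence of $Q_2f$, and the others exchange neighbouring entries of the list.

Now apply the inductive hypothesis, with $b_1,\dots,b_4$ invertible, to a word of $\mathcal W$ involving $sc_h$ or $fc_h$. It shows that the only other word involving $s$ or $f$ that can be reached by old relations is obtained by exchanging $sc_h$ with $fc_hb_h^e$. Since the exponents of the $b_h$ must remain nonnegative, and omitting the factor $C$, the possible exchanges are
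$$\begin{aligned}
Q_1sc_1&\sim Q_1fc_1b_1w_0,& Q_2sc_2w_j&\sim Q_2fc_2v_0w_j,\\
Q_3fc_3v_ew_j&\sim Q_3sc_3B^ew_j,& Q_4fc_4b_4B^ew_{e-1}&\sim Q_4sc_4B^{e^2}.
\end{aligned}$$
These stay within $\mathcal W$, and together with the new relations they join $SC$ to $FCB^{e^2}$.

Each side of a new relation involves one of $S,F,s,f$, and the old relations do not affect the new generators. So every word equivalent to $SC$ is obtained from $\mathcal W$ by old relations. The only such words involving $S$ or $F$ are $SC$ and $FCB^{e^2}$. □

Let $A$ be the polynomial ring over $\mathbb F_p$ on the generators of $\mathcal P_n$ and one further variable $t$. Write each side of each relation as a string of letters. Let $W$ be the set of initial segments, including the empty one, of these strings and of the strings $SC_1$ and $F$. In the free $A$-module with basis $\{\varepsilon_w\}_{w\in W}$, set $\varepsilon=\varepsilon_{SC_1}$. We let $M$ be the matrix with the following columns.

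(a) $t\varepsilon_{wx}-x\varepsilon_w$, for each nonempty string $wx\in W$ with last letter $x$.

(b) $t\varepsilon_u-t\varepsilon_v$, for each relation $u=v$.

(c) $t\varepsilon_F$.

(d) $x\varepsilon$, for each generator $x$ of $\mathcal P_n$.

This matrix has $14n+11$ variables, at most $100n+44$ rows and at most $124n+58$ columns.

**Proposition 4.2.** *The annihilator of $\varepsilon$ in $\operatorname{Coker}M$ is generated by the variables other than $t$, together with $t^\ell$ for some finite $\ell>2^{2^n}$.*

*Proof.* The annihilator is homogeneous, and contains the variables other than $t$ by (d). Put $e=2^{2^n}$.

After setting $t=1$, the columns (a)–(c) give $\varepsilon_w=w\varepsilon_\emptyset$, $(u-v)\varepsilon_\emptyset=0$ and $F\varepsilon_\emptyset=0$. By Lemma 4.1, we then have $\varepsilon=FC_1B_1^e\varepsilon_\emptyset=0$. Homogenizing, we see that some power of $t$ annihilates $\varepsilon$.

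Consider the linear functional on the polynomial degree $e$ part of the free module which sends $t^j\mu\varepsilon_w$ to $1$ if $\mu w\sim SC_1$, and to $0$ otherwise. Here $\mu$ is a monomial not involving $t$. The functional vanishes on multiples of the columns (a) and (b). By Lemma 4.1 it vanishes on multiples of (d). It also vanishes on multiples of (c), because $\mu F\sim SC_1$ forces $\mu$ to have degree $e+1$. Since it sends $t^e\varepsilon$ to $1$, we have $\ell>e$. □

## 5. Generators and annihilators

Let $M_0$ and $M_1$ be obtained from the matrix $M$ of §4 by adjoining a last column, equal to $0$ and to $t\varepsilon$ respectively. Both have size $b\times c$, with $c\le124n+59$. Write $z=z_c$, and write $\theta$ for the exterior generator corresponding to $\varepsilon$. The group in Theorem 1.2 is
$$G=G_0\times G_1,\qquad G_0=G(M_0),\quad G_1=G(M_1).$$

Its order is at most $p^{1400n+666}$, and it is nonabelian. Each column has at most two nonzero entries, each of them a variable up to sign. So keeping only the coordinate $w_k$ and the coordinates $u_i,v_j$ occurring in column $k$ defines a homomorphism to a group of order at most $p^{13}$. Together with the coordinates $u_i$, $v_j$ and the two cyclic factors, these homomorphisms embed $G$ in a product of at most $476n+230$ groups of order at most $p^{13}$. Taking regular representations gives the required permutation representation.

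Part (i) of Theorem 1.2 follows from Theorem 3.1. Since $G_0$ and $G_1$ are retracts of $G$, it is enough to prove (ii) for $G_1$ and (iv) for $G_0$.

**Theorem 5.1.** *For $R$ as in Theorem 1.2(ii), the algebra $H^*(G_1,R)$ is not generated in degrees less than $2\ell$.*

*Proof.* If $R=\mathbb Z$ we may localize at $p$, so suppose that $R$ is local with residue field $\Bbbk$. Define a homomorphism of graded algebras
$$\Psi\colon H^*(G_1,\Bbbk)\to\Bbbk[t,z]/(z^2)$$
by sending $x_0$ and $t$ to $t$, sending $z$ to $z$, and sending all other generators to zero.

Suppose that $\beta h=0$, and let $\sum f_kz_k$ be the component of $h$ in $\bigoplus A[x_0]z_k$. By the homogeneity of (3.2), the vector $(f_k)$ is in the kernel of $M_1$. After substituting $t$ for $x_0$, this shows that $tf_c$ annihilates $\varepsilon$ in $\operatorname{Coker}M$. By Proposition 4.2, $\Psi(f_c)$ is divisible by $t^{\ell-1}$. So by Lemma 2.2, the image of $H^*(G_1,R)$ under $\Psi$ lies in
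$$\Bbbk[t]\oplus t^{\ell-1}z\,\Bbbk[t].$$
In particular, every class of degree less than $2\ell$ maps into the subalgebra $\Bbbk[t]$.

On the other hand, $t^\ell\varepsilon\in\operatorname{Im}M$. So there is a homogeneous $h=\sum f_kz_k$ with $f_k\in A$, $\beta h=0$ and $f_c=t^{\ell-1}$. By Lemma 2.3(i), some $x_0h+\alpha_0h'$ is integral, and therefore comes from $H^*(G_1,R)$. Its image under $\Psi$ is $t^\ell z$, which is not in $\Bbbk[t]$. □

This proves part (ii). Apply Lemma 2.1(i) to $H^*(G,\mathbb Z_{(p)})$ as a module over the Dickson classes. Once $2\ell>|G|^2$, we obtain
$$\mathsf{Reg}\,H^*(G,\mathbb Z)\ge2\ell-|G|^2.$$
This exceeds $2^{2^n}$ for large $n$, which proves (iii).

For (iv), take the integral lift of $t$ from Theorem 3.1, and take $\xi=\tilde\beta(\alpha_0\theta)\in H^3(G_0,\mathbb Z)$. By Propositions 3.5 and 4.2, we have $t^k\xi=0$ if and only if $k\ge\ell$.

## 6. The additive structure

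In this section we prove Theorem 1.2(v). A generator of large degree need not show up in a Hilbert series, because its contribution may cancel with others. We rule out cancellation by comparing $G_0$ with $G_1$.

The two groups have the same modules $X$ and $U$ in (3.4). Their Bocksteins $\partial_0$ and $\partial_1$ are related by
$$\partial_1=\partial_0+t\theta\,\frac{\partial}{\partial z}.$$

**Proposition 6.1.** *The Hilbert series of $H(X,\partial_0)$ minus that of $H(X,\partial_1)$ is a polynomial $\Delta(T)$ with nonnegative coefficients, of degree at least $2\ell-1$.*

*Proof.* Filter $(X,\partial_1)$ by the degree in $z$. The filtration is finite, and gives a spectral sequence of finitely generated graded $A$-modules
$$E^1=H(X,\partial_0)\Rightarrow H(X,\partial_1).$$
Thus $\Delta(T)$ is $1+T^{-1}$ times the sum of the Hilbert series of the images of the finitely many differentials $d^i$, $i\ge1$. We claim that these images are finite dimensional.

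Let $v$ be any variable of $A$. The filtered complex $X$ is a direct summand of $\tilde X=A[z_1,\dots,z_c]\otimes\Lambda(\theta_j)$. By Proposition 4.2, the element $\varepsilon$ lies in the image of $M$ after $v$ is inverted. So there is an element $\omega=\sum_{k<c}f_kz_k$, with $f_k\in A[v^{-1}]$, such that $\partial_0\omega=t\theta$.

The algebra automorphism of $\tilde X[v^{-1}]$ which sends $z$ to $z-\omega$ and fixes the other generators is a filtered isomorphism
$$(\tilde X[v^{-1}],\partial_0)\cong(\tilde X[v^{-1}],\partial_1).$$
Since $\partial_0$ preserves the degree in $z$, all the $d^i$ vanish after $v$ is inverted. This holds for every $v$, and the claim follows. So $\Delta$ is a polynomial with nonnegative coefficients.

Finally, $d^1$ sends the class of $t^{\ell-2}z$ to the class of $t^{\ell-1}\theta$. The latter has degree $2\ell-1$, and it is nonzero by (3.3) and Proposition 4.2. □

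*Proof of Theorem 1.2(v).* Let $h_0$ and $h_1$ be the Hilbert series of $\operatorname{Ker}\beta/\operatorname{Im}\beta$ for $G_0$ and $G_1$, and let $h_U$ be that of $U$. By (3.4),
$$h_0-h_1=\Delta\,h_U.$$
Each of $h_0,h_1,h_U$ is a nonzero polynomial divided by $(1-T^2)^{a+b+1}(1-T^{2p})^c$. So each has degree at least $-\kappa$, where $\kappa=2(a+b+1)+2pc=O(pn)$. By Proposition 6.1, one of $h_0,h_1$ has degree at least $2\ell-1-\kappa$. Hence
$$\deg(h_0h_1)\ge2\ell-1-2\kappa>2^{2^n}$$
for large $n$.

By the Künneth formula, $h_0h_1$ is the Hilbert series of $\operatorname{Ker}\beta/\operatorname{Im}\beta$ for $G$. Writing $g=\dim H^1(G,\mathbb F_p)$, we therefore have
$$h_0h_1=(1-T)^{-g}-(1+T^{-1})\sum_k\nu_kT^k.$$
So $\sum\nu_kT^k$ has the same degree as $h_0h_1$. In that degree, $\nu_k$ differs from its quasi-polynomial. □

## 7. Associated primes

Associated primes are understood here over the even degree part of the cohomology ring.

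*Proof of Theorem 1.6.* We first find a matrix $M$ of linear forms over $A=\mathbb F_p[x_1,\dots,x_a]$ whose cokernel has a homogeneous element $h$ with annihilator $\mathfrak q$. If $\mathfrak q$ is maximal, take the row $(x_1,\dots,x_a)$. Otherwise use the truncation $(A/\mathfrak q)_{\ge d}$, which has a linear presentation for large $d$ by Eisenbud and Goto [7].

Let $G=G(M)$, so that $\tilde A=\mathbb F_p[x_i,y_j,z_k]$. Let $\pi\colon H^{\rm even}(G,\mathbb Z)\to\tilde A$ be the natural map, and set $\xi=\tilde\beta(\alpha_0h)$. If $g$ is homogeneous of even degree, then the reduction of $g^p$ is $\pi(g)^p\in A'$. By Proposition 3.5,
$$g^p\xi=0\iff\pi(g)^p\in\mathfrak qA'\iff\pi(g)\in\mathfrak q\tilde A.$$
So the radical of the annihilator of $\xi$ is the prime ideal $\pi^{-1}(\mathfrak q\tilde A)$. Being minimal over the annihilator of an element, it is an associated prime. □

## 8. Bounding the regularity

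Let $P$ be a group of order $q=p^m>1$ and $p$-rank $r$. Let $u\ge1$ be an integer such that
$$\dim H^k(P,\mathbb F_p)\le\binom{u+k-1}{k}\quad\text{for all }k.\tag{8.1}$$
We may always take $u=m$, by the spectral sequences of a central series with factors of order $p$.

**Theorem 8.2.** *For $1\le j\le m$ we have $\mathsf{Reg}\,H^*(P,\mathbb Z/p^j)<\frac12q^{7ru2^r}$.*

*Proof.* Let $R$ be the localization at $(p)$ of a polynomial ring in one variable over $\mathbb Z/p^j$. This is a faithfully flat Artinian local extension, of length $j$ and with infinite residue field. So we may work with $H^*(P,R)$.

The integer $d=2q\prod_{i=1}^r(p^i-1)$ is divisible by the degree of each Dickson class. It satisfies $rd\le q^{r+2}\le q^{3r}$. Raise the Dickson classes to powers of degree $d$, and let $\Sigma$ be the polynomial ring over $R$ on these $r$ elements. For a finitely generated graded $\Sigma$-module $H$, set
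$$\rho(H)=\max_s\{a^s(H)+sd\}\ge\mathsf{Reg}\,H.$$

We construct bounded complexes $X_0,\dots,X_r$ of $RP$-modules, beginning with $X_0=R$. Write $H_i=H^*(P,X_i)$. Given $X_i$, choose a linear form $\eta_{i+1}\in\Sigma^d$ which is independent mod $p$ of $\eta_1,\dots,\eta_i$ and lies in no nonmaximal associated prime of $H_i$. This is possible because the residue field is infinite. The kernel $K_i$ of $\eta_{i+1}$ on $H_i$ then has finite length. Let $X_{i+1}$ be the cone of $\eta_{i+1}\colon X_i[-d]\to X_i$ in the derived category. We obtain exact sequences
$$0\to H_i/\eta_{i+1}H_i\to H_{i+1}\to K_i[1-d]\to0.\tag{8.3}$$
In particular, each $H_i$ is finitely generated over $\Sigma$ and vanishes in negative degrees.

By (8.3), every $\eta_i$ acts nilpotently on $H_r$, so $H_r$ has finite length. The complex $X_r$ is exact above degree $e=r(d-1)$. Let $Y$ be the module of cycles of degree $e$ in an injective resolution of $X_r$ over $\mathbb ZP$. Then $H_r^{e+k}=H^k(P,Y)$ for $k\ge1$. A module for a $p$-group whose Tate cohomology vanishes in two consecutive degrees is cohomologically trivial [12, Chapter IX]. So $H_r$ vanishes above degree $e$. Using (8.1) and (8.3), we get
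$$\lambda(H_r)\le2^r\sum_{k\le e}\lambda(H_0^k)\le2^rm\binom{u+e}{u}\le2^rm(rd)^u.$$

Set $N_r=2^rm(rd)^u$ and $N_i=2N_{i+1}^2$. We prove by downward induction on $i$ that
$$\rho(H_i)<dN_i,\qquad\lambda(H^0_{\mathfrak m}H_i)\le N_i.\tag{8.4}$$
The case $i=r$ has just been established. For $i<r$, write $\eta=\eta_{i+1}$, $N=N_{i+1}$ and $L=H^0_{\mathfrak m}H_i$.

Since $\eta$ is injective on $H_i/L$, the module $L/\eta L$ embeds in $H_i/\eta H_i$, and hence in $H^0_{\mathfrak m}H_{i+1}$. Therefore
$$\lambda(K_i)=\lambda(L/\eta L)\le N.$$
By (8.3) and Lemma 2.1(ii), the module $K_i[1-d]$ is generated in degrees less than $dN$. It is killed by $\mathfrak m^N$, so its top degree is less than $dN+d(N-1)$. The top degree of $L$ equals that of $K_i$, so $a^0(H_i)<2dN$.

The local cohomology sequence of (8.3) now gives
$$a^s(H_i/\eta H_i)+sd<2dN\quad\text{for all }s,$$
the term $K_i[1-d]$ contributing only when $s=1$. Since $K_i$ has finite length, there are also exact sequences
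$$H^s_{\mathfrak m}(H_i/\eta H_i)\to(H^{s+1}_{\mathfrak m}H_i)[-d]\xrightarrow{\eta}H^{s+1}_{\mathfrak m}H_i.$$
Elements of top degree are killed by $\eta$, so $a^{s+1}(H_i)+d\le a^s(H_i/\eta H_i)$, as in Lemma 4.3 of [2]. It follows that $\rho(H_i)<2dN\le dN_i$. Finally, $\eta^{2N}L=0$ for degree reasons, and so $\lambda(L)\le2N\lambda(L/\eta L)\le N_i$. This proves (8.4).

We have $2N_0=(2N_r)^{2^r}$ and $2N_r\le q^{2+3ru}\le q^{5ru}$. Thus
$$\mathsf{Reg}\,H_0<dN_0\le\tfrac12q^{3r+5ru2^r}\le\tfrac12q^{7ru2^r}.\qquad\square$$

**Proposition 8.5.** *We have $\mathsf{Reg}\,H^*(P,\mathbb Z_{(p)})\le\max\{1,\mathsf{Reg}\,H^*(P,\mathbb Z/q)\}$.*

*Proof.* Write $\sigma$ for the right hand side. Let $H=H^*(P,\mathbb Z_{(p)})$ and $I=H^{>0}$. Since $qI=0$, there are exact sequences
$$0\to H/qH\to H^*(P,\mathbb Z/q)\to I[1]\to0,\qquad0\to I\to H/qH\to\mathbb Z/q\to0.$$
They give
$$a^s(H/qH)+s\le\max\{\sigma,\;a^{s-1}(I)+s-1\},\qquad a^s(I)+s\le\max\{1,\;a^s(H/qH)+s\}.$$
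Induction on $s$ shows that $\mathsf{Reg}\,I\le\sigma$. The quotient $H/I$ is concentrated in degree zero, so $\mathsf{Reg}\,H\le\sigma$. □

## 9. Computing integral cohomology

We can now say when a computation of integral cohomology is certain to be complete.

**Theorem 9.1.** *Let $G$ be a finite group whose Sylow $p$-subgroup $P$ has order $q=p^m>1$ and $p$-rank $r$. Let $u$ satisfy (8.1), and set $D_p=q^{8ru2^r}$. Then $H^*(G,\mathbb Z_{(p)})$ has regularity at most $D_p$, and has generators and relations as a graded commutative algebra in degrees at most $D_p$. For each $j\ge1$, the number of cyclic summands of order $p^j$ in $H^k(G,\mathbb Z)$ is a quasi-polynomial in $k$ for $k>D_p$.*

*Proof.* Set $D'=q^{7ru2^r}$, so that $2D'\le D_p$. By §8 and transfer, $H^*(G,R)$ has regularity at most $D'/2$ when $R$ is $\mathbb Z_{(p)}$ or $\mathbb Z/p^j$ with $j\le m$.

The degrees of the Dickson classes sum to at most $q^2\le D'/2$. By Lemma 2.1(i), $H^*(G,\mathbb Z_{(p)})$ has a presentation as a module over these classes in degrees at most $D'$. To obtain an algebra presentation, we adjoin the relations expressing the product of two module generators in terms of the module generators. These have degree at most $2D'$.

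For $k\ge1$, let $f_j(k)$ be the length of $H^k(G,\mathbb Z)/p^j$. The universal coefficient theorem gives
$$\sum_{k\ge0}\lambda\bigl(H^k(G,\mathbb Z/p^j)\bigr)T^k=j+(1+T^{-1})\sum_{k\ge1}f_j(k)T^k.\tag{9.2}$$
By Lemma 2.1(iii), $f_j(k)$ is a quasi-polynomial for $k>D_p$ when $j\le m$. Moreover $f_0=0$, and $f_j=f_m$ for $j\ge m$. The number of summands of order $p^j$ is $2f_j-f_{j-1}-f_{j+1}$. □

*Proof of Theorem 1.3.* Taking $u=m$ and using $2^r\le q\le N$, we get $\log_2D_p\le8N(\log_2N)^3$ for each prime $p$ dividing $N$. The ideal $H^{>0}(G,\mathbb Z)$ is the direct sum of its primary parts. So we obtain a presentation over $\mathbb Z$ by combining the local presentations, clearing denominators, and adding the relation that each $p$-primary generator is killed by $|G|_p$. □

*Proof of Corollary 1.4.* For the lower bounds, apply Theorem 1.2 with $p=2$ and $n$ as large as the order or the permutation degree allows. The first upper bound is Theorem 1.3. For a permutation group of degree $d$ we have $p\le d$ and $r\le m\le d$, so Theorem 9.1 gives $\log_2\log_2D_p=O(d)$. □

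*Proof of Corollary 1.5.* Generation in a given range of degrees can be tested after localizing at the prime ideals of $R$. If $R_{\mathfrak p}$ contains a prime field $\mathbb F$, then $H^*(G,R_{\mathfrak p})=H^*(G,\mathbb F)\otimes R_{\mathfrak p}$. This is generated in degrees less than $|G|$, by Proposition 0.3 of [13] in positive characteristic and trivially in characteristic zero.

If $R_{\mathfrak p}$ contains no field, then its residue field has characteristic $p>0$, and $p\ne0$ in $R_{\mathfrak p}$. So Theorem 1.2(ii) applies, and we may take $c=1/(1500\log_2p)$. □

**Remarks 9.3.** (i) With $j=1$, equation (9.2) and Symonds' theorem show that $f_1(k)$ is a quasi-polynomial for all $k\ge1$, as stated in §1. So the number of cyclic summands settles at once, although by Theorem 1.2(v) their orders may take exponentially long to do so.

(ii) Suppose that every subgroup of $P$ can be generated by $s$ elements. Theorem 1.2 of [14] says that (8.1) holds with $u=s(\lceil\log_2s\rceil+4)$. Since $r\le s$, the bound $D_p$ is then polynomial in $|P|$, with exponent depending only on $s$. Thus exponential growth requires unbounded rank.

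(iii) Let $u$ and $v$ be words in any finitely presented commutative monoid. Form the matrix with columns (a) and (b) of §4, including the initial segments of $u$ and $v$ in $W$. On setting $t=1$, its cokernel becomes the monoid algebra. By Proposition 3.5, the class $\tilde\beta(\alpha_0(\theta_u-\theta_v))$ is killed by a power of $t$ if and only if $u\sim v$.

This word problem is complete for exponential space [9]. It is therefore EXPSPACE-hard to decide whether an integral class of degree three is killed by some power of a class of degree two. Here the group is given by a power-commutator presentation, and the classes by homomorphisms to cyclic groups as in §3.

(iv) We have not tried to optimize the exponent $1/1600$ in Corollary 1.4, and we do not know the best possible value.
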